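\documentclass[10pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{subsection}
\newcommand{\para}[1][]{\par\medskip\refstepcounter{subsubsection}\noindent\textbf{\thesubsubsection. #1}\ }
\newtheorem{theorem}{Theorem}[subsubsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AAA}{\mathbb A}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ggo}{\mathfrak g}
\newcommand{\hgo}{\mathfrak h}
\newcommand{\sgo}{\mathfrak s}
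\newcommand{\ago}{\mathfrak a}
\newcommand{\bgo}{\mathfrak b}
\newcommand{\ngo}{\mathfrak n}
\newcommand{\wgo}{\mathfrak w}
\newcommand{\nc}{\mathcal N}
\newcommand{\oc}{\mathcal O}
\newcommand{\mc}{\mathcal M}
\newcommand{\xc}{\mathcal X}
\newcommand{\yc}{\mathcal Y}
\newcommand{\dc}{\mathcal D}
\newcommand{\pc}{\mathcal P}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\eps}{\varepsilon}

\title{On the unipotent contribution and the relative Weyl law\\ for symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every symmetric subgroup $H$ of a semisimple group over $\QQ$, we prove a relative Weyl law for the $H$-periods of cusp forms, with test functions that are very cuspidal at one prime. The leading term is not always the one known on compact manifolds. We compute it under an ellipticity condition, which we then remove for the Guo-Jacquet, linear and orthogonal periods, among others. It is a sum of integrals over Slodowy slices, indexed by nilpotent orbits with reductive centralizer. The zero orbit gives the expected term. The others are the magical orbits of higher Teichm\"uller theory, and their contribution comes from the cusp. The proof rests on an exact expansion of the unipotent contribution under dilation and on an inequality between weights that needs no classification.
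\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The statement}

\para\label{S:setting}
Let $G$ be a connected semisimple group over $\QQ$; number fields are included by restriction of scalars. Let $\theta\neq1$ be an involution of $G$ and let $H$ be the neutral component of $G^\theta$. We write $\ggo=\hgo\oplus\sgo$ for the eigenspaces of $\theta$ and we put $n=\dim\sgo$. Let $\nc\subset\sgo$ be the nilpotent cone. Let $\AAA=\RR\times\AAA_\fin$ be the ring of ad\`eles and $[H]=H(\QQ)\backslash H(\AAA)$. The period of a cusp form $\varphi$ on $[G]$ is
$$\pc_H(\varphi)=\int_{[H]}\varphi(h)\,dh.$$

The Killing form and a Cartan involution commuting with $\theta$ define a Euclidean norm on $\ggo(\RR)$. We deduce Haar measures on $G(\RR)$ and $H(\RR)$ and a left invariant Laplacian $\Delta\geq0$ on $G(\RR)$. Let $f\in\Cc(G(\AAA_\fin))$ be bi-invariant under an open compact subgroup $K$. Let $(\varphi_i)$ be an orthonormal basis of $L^2_{\rm cusp}([G])^K$ with $\Delta\varphi_i=\lambda_i\varphi_i$. A \emph{relative Weyl law} is an asymptotic formula for
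$$W(T,f)=\sum_{\lambda_i\leq T^2}|\pc_H(R(f)\varphi_i)|^2 .$$
Put $B=\{\xi\in\sgo(\RR):2\pi|\xi|\leq1\}$. Let $\|f\|_H$ be the $L^2$-norm of $g\mapsto\int_{H(\AAA_\fin)}f(hg)\,dh$ on $H(\AAA_\fin)\backslash G(\AAA_\fin)$. When $[H]$ has finite volume, Zelditch's formula for compact manifolds \cite{Ze} suggests that
\begin{equation}\label{eq:naive}
\lim_{T\to\infty}T^{-n}\,W(T,f)=\vol([H])\,\vol(B)\,\|f\|_H^2 .
\end{equation}
As $f$ varies, this would say that cusp forms, weighted by their periods, are distributed according to the Plancherel measure of the symmetric space.

\para
We say that $f=f_u\otimes f^u$ is \emph{very cuspidal} at the prime $u$ if $\int_{N(\QQ_u)}f_u(g\nu g')\,d\nu=0$ for all $g,g'\in G(\QQ_u)$ and all unipotent radicals $N$ of proper parabolic $\QQ$-subgroups. For instance $f_u$ may be a coefficient of a supercuspidal representation. For such functions and for the Guo-Jacquet pair $(GL_k(D),GL_k(E))$, Chaudouard \cite{Ch} expanded the unipotent contribution of the relative trace formula and showed that the zero orbit dominates under dilation. He mentioned a relative Weyl law as a possible application.

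We prove such a law for all symmetric spaces. It turns out that \eqref{eq:naive} is false in general, because the zero orbit need not dominate.

\para\label{S:I}
We call $e\in\nc$ \emph{magical} if its centralizer $H_e$ is reductive. Thus $0$ is magical. The name comes from \cite{BCGGO}, see remark \ref{rq:magic}. A magical $e\in\nc(\QQ)$ lies in a unique $\mathfrak{sl}_2$-triple $(e,h_e,e^-)$ with $h_e\in\hgo$ and $e^-\in\sgo$; for $e=0$ the triple is zero. Let $S_e=e+\sgo^{e^-}$ be its Slodowy slice, where the exponent denotes a centralizer. Let $\ago_e$ be the real Lie algebra of the maximal $\QQ$-split central torus of $H_e^\circ$. We put $A_e=\exp(\ago_e)$ and
$$\Pi_e=\{y\in\ago_e:\text{ the eigenvalues of }\ad(y-h_e/2)\text{ on }\sgo^{e^-}\text{ are }>-1\}.$$
This is a bounded open polytope, of volume $1$ by convention if $\ago_e=0$. For a function $\Psi$ on $\sgo(\AAA)$ we set
\begin{equation}\label{eq:Ie}
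I_e(\Psi)=\vol(\Pi_e)\int_{A_eH_e(\QQ)\backslash H(\AAA)}\ \int_{S_e(\AAA)}\Psi(h^{-1}\xi)\,d\xi\,dh .
\end{equation}
Let $r$ be the maximum of $\dim\ago_e$ over the magical $e\in\nc(\QQ)$, and let
$$I(\Psi)=\sum_eI_e(\Psi),$$
where $e$ runs over the $H(\QQ)$-orbits of magical elements with $\dim\ago_e=r$.

Let $k$ be $\QQ$ or a completion $\QQ_v$. An element of $\sgo(k)$ is \emph{elliptic} if none of its $H(k)$-conjugates lies in a $\theta$-stable proper parabolic subalgebra defined over $\QQ$. A function $\Psi$ on $\sgo(\AAA)$ or $\sgo(\AAA_\fin)$ is \emph{elliptic} if there is a place $v$ such that $\Psi(\xi)=0$ whenever $\xi_v$ is not elliptic.

\para
To $f$ we attach a function $\Phi_\fin=\Phi_u\otimes\Phi^u_\fin\in\Cc(\sgo(\AAA_\fin))$ such that
$$\Phi_\fin(X)=\int_{H(\AAA_\fin)}(f*f^*)(\exp(X)h)\,dh\qquad(X\in\nc(\AAA_\fin)),$$
where $f^*(g)=\overline{f(g^{-1})}$. Its values outside the nilpotent cone may be chosen freely. Note that $\Phi_\fin(0)=\|f\|_H^2$. A hat denotes the Fourier transform. Here is our main result.

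\begin{theorem}\label{thm:main}
Let $(G,H)$ be any symmetric pair and let $f$ be very cuspidal at $u$.
\begin{enumerate}
\item There is an integer $j\geq0$ such that $T^{-n}(\log T)^{-j}W(T,f)$ has a finite limit, and this limit is positive if $j>0$.
\item If $\hat\Phi_\fin$ is elliptic, then
\begin{equation}\label{eq:main}
\lim_{T\to\infty}\frac{W(T,f)}{T^{n}(\log T)^{r}}=I(\mathbf 1_B\otimes\hat\Phi_\fin),
\end{equation}
and the right-hand side converges absolutely.
\item Formula \eqref{eq:main} holds with no condition on $\hat\Phi_\fin$ in each of the following cases:
\begin{enumerate}
\item for some prime $w\neq u$, the space $\sgo(\QQ_w)$ contains an elliptic element and no non-zero magical element (for a pair defined over a number field, one finite place $w\nmid u$ of that field is enough);
\item the pair has maximal rank, that is, $\sgo$ contains a Cartan subalgebra of $\ggo$;
\item $G=PGL_{2k}$ and $H=(GL_k\times GL_k)/\mathbb G_m$.
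\end{enumerate}
\end{enumerate}
\end{theorem}

Functions to which assertion 2 applies are built in lemma \ref{lem:type}. Three classical periods already show three different behaviours.

\begin{corollary}\label{cor:ex}
Let $f$ be very cuspidal.
\begin{enumerate}
\item For the Guo-Jacquet pair over any number field, taken modulo the center, \eqref{eq:naive} holds.
\item For the linear periods of case (c), $W(T,f)/(T^{2k^2}\log T)$ tends to
$$\vol(\Pi_0)\,\vol(A_0H(\QQ)\backslash H(\AAA))\,\vol(B)\,\|f\|_H^2 .$$
\item Let $G=SL_k$ and $H=SO(Q)$ with $k\geq3$. If the quadratic form $Q$ is not split, \eqref{eq:naive} holds. If $Q$ is split, one must add to its right-hand side the terms $I_e(\mathbf 1_B\otimes\hat\Phi_\fin)$ of the regular nilpotent orbits. There are $f$ for which their sum is strictly positive.
\end{enumerate}
\end{corollary}

\begin{remark}
The cuspidality hypothesis is essential to our method, so we say nothing about cusp forms of level one. For a pair outside (a), (b), (c) and a non-elliptic $\hat\Phi_\fin$, we prove that the law exists but we do not identify its constant.
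\end{remark}

\subsection{The methods}

\para
A smoothed form of $W(T,f)$ equals the unipotent contribution of a function dilated by $t=1/T$. This is shown in section \ref{sec:unip}. For every symmetric pair, we prove that this contribution is exactly a finite combination of the functions $t^{d}(\log t)^j$, where
$$d=d(X)=\tfrac12\trace(\ad h_X\,|\,\hgo^X)\geq0$$
for some nilpotent $X$ (theorem \ref{thm:homog}). As in Arthur's work \cite{Ar}, we use the classification of invariant distributions on the nilpotent cone. Unlike \cite{Ch}, we do not attach a convergent integral to each orbit. The exponent $d(X)$ vanishes precisely when $X$ is magical.

\para
That argument gives no information on the coefficients. To find the leading one, we apply the Poisson formula and count elliptic lattice points in an expanding region, on average over $[H]$ (theorem \ref{thm:count}). The part of the cusp at height $T^x$ contributes at most $T^{n+\eps(x)}$, for a piecewise linear function $\eps$. The key point is proposition \ref{prop:key}: one has $\eps(x)\leq0$, and equality forces the points onto the slice of a magical element.

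\para
Counts of this kind underlie the work of Bhargava and Shankar \cite{BS}. For the pairs of maximal rank and type ADE, the cusp was estimated one type at a time; see Laga \cite{La}, who asks for a uniform argument. The points that live in the cusp were counted for orthogonal groups by Shankar, Siad, Swaminathan and Varma \cite{SSSV}; see also Oller \cite{Ol}. Their reducible orbits are the prototype of our terms $I_e$. The equality case of proposition \ref{prop:key} leads to a bijectivity condition which also characterizes the minima of Hitchin's function on spaces of Higgs bundles \cite{BGG}. In that setting, magical elements produce extra connected components \cite{BCGGO}.

On the spectral side, the relative Weyl law of Getz and Hahn \cite{GH} concerns restriction norms rather than periods. Nelson and Venkatesh \cite{NV} average Gross-Prasad periods on compact quotients. Chaudouard and Li \cite{CL} establish a general trace formula for linear periods.

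\section{Infinitesimal situation}

\subsection{Notations}

\para
We write $h\xi$ for $\mathrm{Ad}(h)\xi$ and $\langle\cdot,\cdot\rangle$ for the Killing form. Positive real numbers act on $\sgo(\AAA)$ through the archimedean component. Adelic vector spaces and unipotent groups carry the measure for which the rational points have covolume $1$. Let $\psi$ be the character of $\AAA/\QQ$ with $\psi_\infty(s)=\exp(2i\pi s)$. We put $\hat\Phi(\xi)=\int\Phi(X)\psi(\langle\xi,X\rangle)\,dX$, with the self-dual measure at each place.

\para[Split elements.]
Fix a maximal $\QQ$-split torus of $H$, with real Lie algebra $\ago$, and a minimal parabolic $\QQ$-subgroup containing it. Let $\ago^+$ be the closed positive chamber and $2\rho$ the sum of the positive roots. The letters $\alpha$ and $\beta$ denote the weights of $\ago$ on $\hgo$ and on $\sgo$ respectively, counted with multiplicity. Each family is stable under change of sign.

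An element $x\in\hgo(\RR)$ is \emph{split} if it lies in the Lie algebra of a $\QQ$-split subtorus of $H$. Then $x$ is $H(\QQ)$-conjugate to a unique element of $\ago^+$, and the eigenspaces of $\ad x$ are defined over $\QQ$. We write $\sgo_{x=c}$, $\sgo_{x>c}$, $\hgo_{x\geq c}$, etc.\ for the sums of eigenspaces with the indicated eigenvalues. Spaces of split elements are measured by the Killing form.

The $\theta$-stable proper parabolic $\QQ$-subalgebras are the $\ggo_{x\geq0}$ with $x\neq0$ split. Indeed such a subalgebra has a $\theta$-stable Levi factor over $\QQ$, and one takes for $x$ the central element of this factor which is dual to the modular character.

\para[Elliptic elements.]\label{S:ell}
The elliptic set of $\sgo(\QQ_v)$ is open, because the flag varieties of $H$ are compact. A rational element which is elliptic in $\sgo(\QQ_v)$ is elliptic.

Suppose the pair has maximal rank, and let $\disc$ be the restriction to $\sgo$ of the discriminant of $\ggo$. If $\disc(\xi)\neq0$ then $\hgo^\xi=0$, since $\dim\sgo^\xi-\dim\hgo^\xi=\dim\sgo-\dim\hgo$ is the rank of $\ggo$. Such a $\xi$ is elliptic. Otherwise it would be conjugate to an element of some $\sgo_{x\geq0}$, whose component in $\sgo_{x=0}$ has the same discriminant and commutes with $x\neq0$.

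\para[Triples.]\label{S:triples}
Over a field of characteristic $0$, a nilpotent $e\in\sgo$ lies in an $\mathfrak{sl}_2$-triple $(e,h_e,e^-)$ with $h_e\in\hgo$, $e^-\in\sgo$ and $[h_e,e]=2e$. The centralizer of the triple is a Levi factor of $H_e$. The unipotent radical of $H_e$ has Lie algebra $\hgo^e\cap\hgo_{h_e>0}$ and permutes these triples transitively. There are finitely many geometric nilpotent orbits. For all this see \cite{KR}. Consequently
$$d(e)=\tfrac12\trace(\ad h_e\,|\,\hgo^e)$$
takes finitely many values, all in $\frac12\ZZ_{\geq0}$, and it vanishes if and only if $e$ is magical.

Let $x$ be split and $e\in\sgo_{x=-1}(\QQ)$. By the graded Jacobson-Morozov theorem we can choose $h_e\in\hgo_{x=0}$ and $e^-\in\sgo_{x=1}$. Then $y=x+h_e/2$ is split and commutes with the triple. Let $\wgo(k,s)$ be the subspace of $\ggo^{e^-}$ on which $h_e$ acts by $-k$ and $y$ by $s$. It is the sum of its intersections $\wgo_\hgo(k,s)$ and $\wgo_\sgo(k,s)$ with $\hgo$ and $\sgo$. For $0\leq i\leq k$,
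\begin{equation}\label{eq:wt}
x\text{ acts on }\ad(e)^i\,\wgo(k,s)\text{ by }s+k/2-i .
\end{equation}
The form $\langle Z,\ad(e)^kZ'\rangle$ puts $\wgo(k,s)$ and $\wgo(k,-s)$ in duality. Therefore
\begin{equation}\label{eq:dual}
\begin{aligned}
&\wgo_\hgo(k,s)^*\simeq\wgo_\hgo(k,-s)\ \text{ and }\ \wgo_\sgo(k,s)^*\simeq\wgo_\sgo(k,-s)&&\text{if $k$ is even},\\
&\wgo_\hgo(k,s)^*\simeq\wgo_\sgo(k,-s)&&\text{if $k$ is odd}.
\end{aligned}
\end{equation}
The space $\hgo^e$ is the sum of the $\ad(e)^k\wgo_\hgo(k,s)$ for even $k$ and the $\ad(e)^k\wgo_\sgo(k,s)$ for odd $k$. So $e$ is magical if and only if
\begin{equation}\label{eq:crit}
\wgo(k,s)=0\ \text{ for odd }k\qquad\text{and}\qquad\wgo_\hgo(k,s)=0\ \text{ for }k>0 .
\end{equation}
With $y=0$, this criterion is valid over any field of characteristic $0$.

Finally, $\ad(e):\sgo\to\hgo$ has cokernel $\hgo^{e^-}$, and its kernel $\sgo^e$ is dual to $\sgo^{e^-}$. Hence the maps $\ad(e):\sgo_{x=c+1}\to\hgo_{x=c}$ are bijective for all $c>0$ if and only if
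\begin{equation}\label{eq:bij}
\hgo^{e^-}\subset\hgo_{x\leq0}\qquad\text{and}\qquad\sgo^{e^-}\subset\sgo_{x\geq-1}.
\end{equation}

\subsection{Magical elements and an inequality between weights}

\para
For split $x$ we define
$$\eps(x)=\int_0^\infty\big(\dim\sgo_{x>c+1}-\dim\hgo_{x>c}\big)\,dc .$$
Write $a_+=\max(a,0)$. For $x\in\ago^+$, the symmetry of the weights gives
\begin{equation}\label{eq:eps}
\eps(x)=\sum_\beta(\beta(x)-1)_+-2\rho(x)=\sum_\beta(1+\beta(x))_+-n-2\rho(x).
\end{equation}

\begin{lemma}\label{lem:magic}
Let $e\in\nc(\QQ)$ be magical. Let $y\in\ago_e$ and $x=y-h_e/2$.
\begin{enumerate}
\item The trace of $y$ on $\sgo^{e^-}$ is zero, and $\Pi_e$ is a bounded neighborhood of $0$.
\item If $y$ is in the closure $\overline\Pi_e$, then $\eps(x)=0$.
\item Suppose $y\in\Pi_e$ and let $U$ be the unipotent group with Lie algebra $\hgo_{x>0}$. The action map $U\times S_e\to e+\sgo_{x>-1}$ is an isomorphism over $\QQ$ and preserves the adelic measures.
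\end{enumerate}
\end{lemma}

\begin{proof}
Only even $k$ occur, so by \eqref{eq:dual} the eigenvalues $s$ of $y$ on $\sgo^{e^-}$ come in opposite pairs for each $k$. Thus the trace is zero, and $\Pi_e$ is defined by the inequalities $|s|<1+k/2$. As $y$ is trivial on $\hgo^{e^-}=\hgo^e$, these inequalities bound $\ad y$ on $\ggo$. This proves 1. If $y\in\overline\Pi_e$ then \eqref{eq:bij} holds, which gives 2.

We have $\sgo=[\hgo,e]\oplus\sgo^{e^-}$ and $\hgo^e\subset\hgo_{x=0}$. If $y\in\Pi_e$ we also have $\sgo^{e^-}\subset\sgo_{x>-1}$. So the differential at $(1,e)$ of the map in 3 is bijective. Give $\hgo_{x=c}$ the degree $c$ and $\sgo_{x=c}$ the degree $c+1$. In exponential coordinates, the map is a graded polynomial map between positively graded spaces, with invertible linear part. It is therefore triangular, with polynomial inverse and constant rational Jacobian. The product formula gives the assertion on measures.
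\end{proof}

\begin{remark}\label{rq:magic}
Suppose $\ggo$ is absolutely simple and $e\neq0$ is magical. If $Z\in\sgo$ commutes with the triple, then $\ad Z$ kills the lowest weight vectors of all non-trivial $\mathfrak{sl}_2$-submodules, by \eqref{eq:crit}. These submodules generate a non-zero ideal, so $Z=0$. Thus $\theta$ is $+1$ on the trivial submodules and $-1$ on the other highest weight vectors. This is the definition of a magical triple in \cite{BCGGO}. By theorem C of that paper, $\theta$ then corresponds to a real form which is split, Hermitian of tube type, of type $\mathfrak{so}(p,q)$, or quaternionic exceptional. So the absence of magical elements required in case (a) is automatic outside these four families. Our proofs do not use this classification.
\end{remark}

\para
The next result is a converse to assertion 2 of lemma \ref{lem:magic}.

\begin{proposition}\label{prop:key}
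Let $x$ be split and let $\xi\in\sgo_{x\geq-1}(\QQ)$ be elliptic. Then $\eps(x)\leq0$. If $\eps(x)=0$, the component $e$ of $\xi$ in $\sgo_{x=-1}$ is magical and $x+h_e/2\in\overline\Pi_e$.
\end{proposition}

\begin{proof}
For $c\geq0$, consider the map
\begin{equation}\label{eq:inj}
\ad(\xi):\sgo_{x>c+1}\longrightarrow\hgo_{x>c}.
\end{equation}
A non-zero rational element $Z$ of its kernel would be nilpotent, and we would have $\xi\in\ggo^Z\subset\ggo_{h_Z\geq0}$. This contradicts ellipticity. So \eqref{eq:inj} is injective and $\eps(x)\leq0$.

Assume $\eps(x)=0$. The integrand that defines $\eps(x)$ is a right continuous step function, so \eqref{eq:inj} is bijective for every $c\geq0$. Passing to graded spaces, we see that $\ad(e):\sgo_{x=c+1}\to\hgo_{x=c}$ is bijective for every $c>0$. With the notations of \S\ref{S:triples}, condition \eqref{eq:bij} holds. By \eqref{eq:wt},
\begin{equation}\label{eq:neg}
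\wgo_\hgo(k,s)\neq0\ \Longrightarrow\ s\leq-k/2 .
\end{equation}
For even $k$, it follows from \eqref{eq:dual} that $\wgo_\hgo(k,s)=0$ unless $k=s=0$.

We now exclude odd $k$. Write $\ggo=\ggo^{\rm ev}\oplus\ggo^{\rm odd}$ according to the parity of the eigenvalues of $h_e$. Then $\ggo^{\rm odd}=\ngo^+\oplus\ngo^-$, where the $\mathfrak{sl}_2$-modules $\ngo^+$ and $\ngo^-$ are generated respectively by the $\wgo_\sgo(k,s)$ and the $\wgo_\hgo(k,s)$ with $k$ odd. Both are stable under $x$ and $\theta$, and they have the same dimension. By \eqref{eq:neg} and \eqref{eq:dual}, we have $s\leq-k/2$ in $\ngo^-$ and $s\geq k/2$ in $\ngo^+$. Since $\ad(e)$ exchanges $\hgo$ and $\sgo$, formula \eqref{eq:wt} gives
$$\ngo^+\cap\hgo\subset\hgo_{x\geq0},\qquad\ngo^+\cap\sgo\subset\sgo_{x\geq1},\qquad\ngo^-\cap\hgo\subset\hgo_{x\leq0},\qquad\ngo^-\cap\sgo\subset\sgo_{x\leq-1}.$$
The last two inclusions show that
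\begin{equation}\label{eq:odd}
\ggo^{\rm odd}\cap(\hgo_{x>0}\oplus\sgo_{x>-1})\subset\ngo^+ .
\end{equation}
Write $\xi=e+\xi'+\xi''$ with $\xi'\in\ggo^{\rm ev}\cap\sgo_{x>-1}$ and $\xi''\in\ggo^{\rm odd}\cap\sgo_{x>-1}$. Then $\xi''\in\ngo^+$. By the first two inclusions, $[\xi',\ngo^+]$ lies in the left-hand side of \eqref{eq:odd}, hence in $\ngo^+$. Therefore $\xi$ normalizes the subalgebra $\ngo$ generated by $\ngo^+$.

This subalgebra lies in $\ggo_{y>0}$, so it is the Lie algebra of a $\theta$-stable unipotent $\QQ$-subgroup. By Borel and Tits \cite{BT}, the normalizer of a non-trivial unipotent $\QQ$-subgroup lies in a proper parabolic $\QQ$-subgroup which is stable under all automorphisms preserving that subgroup. As $\xi$ is elliptic, we get $\ngo=0$, and so $\ggo^{\rm odd}=0$.

By \eqref{eq:crit}, $e$ is magical. Moreover $\hgo^e=\wgo_\hgo(0,0)$, so the split element $y$ is central in $\hgo^e$, that is, $y\in\ago_e$. The second half of \eqref{eq:bij} says that $y\in\overline\Pi_e$.
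\end{proof}

\subsection{Counting elliptic points}

\para
For a function $\Psi$ on $\sgo(\AAA)$ and $T\geq1$, we put
$$F_T(h)=\sum_{\xi\in\sgo(\QQ)\text{ elliptic}}\Psi(T^{-1}h^{-1}\xi),\qquad N(\Psi,T)=\int_{[H]}F_T(h)\,dh .$$
We write $L=\log T$ and $T^x=\exp(Lx)\in H(\RR)$ for $x\in\ago$.

\begin{theorem}\label{thm:count}
Let $\Psi$ be a Schwartz-Bruhat function on $\sgo(\AAA)$.
\begin{enumerate}
\item We have
$$N(|\Psi|,T)\ll T^n(1+L)^r\sup_\xi\,(1+|\xi_\infty|)^{n+1}|\Psi(\xi)| .$$
The implied constant depends only on a compact subset of $\sgo(\AAA_\fin)$ containing the projection of the support.
\item Assume that $\Psi$ is elliptic or that the pair has maximal rank. Then $I(\Psi)$ converges absolutely and
$$\lim_{T\to\infty}T^{-n}L^{-r}N(\Psi,T)=I(\Psi).$$
\end{enumerate}
\end{theorem}

Assertion 1 is proved in \S\ref{S:bound} and assertion 2 in section \ref{ssec:cusp}.

\para[Reduction theory.]
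We use two classical facts, see \cite{Bo}.
\begin{itemize}
\item[(R1)] There is a compact set $\Omega\subset H(\AAA)$ such that, for measurable $F\geq0$ on $[H]$,
$$\int_{[H]}F\ll\int_{\ago^+}\exp(-2\rho(z))\,\sup_{\omega\in\Omega}F(\exp(z)\omega)\,dz .$$
\item[(R2)] Let $\Omega'\subset H(\AAA)$ be compact. Suppose that $\gamma\exp(z)\Omega'$ meets $\exp(z')\Omega'$, with $z,z'\in\ago^+$ and $\gamma\in H(\QQ)$. Then $z-z'$ is bounded in terms of $\Omega'$. Moreover $\gamma$ lies in a given standard parabolic subgroup once all the roots of its unipotent radical are large enough at $z$.
\end{itemize}

\para[The critical set.]
Let $\Sigma$ be the set of elements of $\ago^+$ that are $H(\QQ)$-conjugate to $y-h_e/2$ for some magical $e\in\nc(\QQ)$ and some $y\in\overline\Pi_e$. It contains $0$, and $\eps$ vanishes on it by lemma \ref{lem:magic}.

The set $\Sigma$ is a finite union of compact polytopes of dimension at most $r$. To see this, conjugate $h_e$ and $\ago_e$ into $\ago$. There are finitely many possibilities for $h_e$, whose eigenvalues are bounded integers. There are finitely many for $\ago_e$, which is the centralizer of $e$ and $\hgo^e$ in $\ago$ and hence an intersection of kernels of weights. There are finitely many for $\Pi_e$, which is defined by some of the inequalities $\beta(y-h_e/2)>-1$.

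\para[Proof of assertion 1.]\label{S:bound}
First let $0\leq\Psi\leq1$ be supported in a fixed compact set. Let $z\in\ago^+$ and $\omega\in\Omega$. The elements $\xi$ that contribute to $F_T(\exp(z)\omega)$ lie in a fixed lattice of $\sgo(\QQ)$, and their coordinates of weight $\beta$ are $O(T\exp\beta(z))$. So there is a constant $c_0\geq1$ with the following property: if $\tau=L+c_0$ and $x=z/\tau$, then all these $\xi$ lie in $\sgo_{x\geq-1}$. By \eqref{eq:eps},
$$\exp(-2\rho(z))\,F_T(\exp(z)\omega)\ll T^n\exp(\tau\eps(x)).$$
Moreover $F_T(\exp(z)\omega)=0$ unless $x$ lies in one of the polyhedra
$$\{x\in\ago^+:\xi\in\sgo_{x\geq-1}\},\qquad\xi\in\sgo(\QQ)\text{ elliptic}.$$
These are finite in number. They are compact, since a ray of direction $x'\neq0$ in one of them would give $\xi\in\sgo_{x'\geq0}$.

Cut them into simplices on which $\eps$ is affine. By proposition \ref{prop:key}, $\eps\leq0$ on each simplex, and its zero set there is a face, possibly empty, contained in $\Sigma$. Using barycentric coordinates, we find $\delta>0$ such that $\eps(x)\leq-\delta\dist(x,\Sigma)$ on all the simplices. As $\Sigma$ is bounded, we obtain
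\begin{equation}\label{eq:major}
\exp(-2\rho(z))\sup_{\omega\in\Omega}F_T(\exp(z)\omega)\ll T^n\exp(-\delta\dist(z,L\Sigma)).
\end{equation}
By (R1), $N(\Psi,T)\ll T^n(1+L)^r$. For a general $\Psi$, we majorize $(1+|\xi_\infty|)^{-n-1}$ by a multiple of $\sum_{i\geq0}2^{-i(n+1)}\mathbf 1_{|\xi_\infty|\leq2^i}$ and we apply this bound with $2^iT$ in place of $T$.\qed

\subsection{Contribution of the cusp}\label{ssec:cusp}

\para
We prove assertion 2 of theorem \ref{thm:count}. The bound of assertion 1 holds for continuous functions and controls their tails. So, after truncating $\Psi$ and taking positive and negative parts, we may assume that it is continuous, non-negative and compactly supported. These operations preserve ellipticity. We allow $I(\Psi)$ to be infinite for the moment.

Call a magical $e\in\nc(\QQ)$ \emph{relevant} if $\dim\ago_e=r$ and $S_e(\QQ)$ contains an elliptic element. Only relevant elements contribute to $I(\Psi)$. Indeed, if $\Psi$ is elliptic at $v$ and $I_e(\Psi)\neq0$, then $S_e(\QQ_v)$ meets the open elliptic set, and $S_e(\QQ)$ is dense in $S_e(\QQ_v)$. In maximal rank, $\disc$ does not vanish identically on $S_e$, because the slice is transverse to the orbit of $e$; we conclude by \S\ref{S:ell}.

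\para[Cells.]\label{S:cells}
Partition $\Sigma$ into finitely many relatively open polytopes, called cells, on each of which every $\alpha$ and every $\beta+1$ has constant sign (positive, negative or zero). Let $\Gamma$ be a cell of dimension $r$ and let $\bgo\subset\ago$ be its direction. The following objects do not depend on $x\in\Gamma$: the spaces $\sgo_0=\sgo_{x=-1}$ and $\sgo_+=\sgo_{x>-1}$, and the parabolic subgroup $P=MU$ of $H$ with Lie algebra $\hgo_{x=0}\oplus\hgo_{x>0}$. The space $\bgo$ is central in $M$.

Let $\mc_\Gamma$ be the set of $e\in\sgo_0(\QQ)$ such that $e+\sgo_+(\QQ)$ contains an elliptic element. We claim that, for each $x\in\Gamma$,
\begin{equation}\label{eq:MG}
\mc_\Gamma=\{e\text{ relevant}:x+h_e/2\in\Pi_e\},
\end{equation}
and that $\ago_e=\bgo$ for these $e$. Let $e\in\mc_\Gamma$. Proposition \ref{prop:key}, applied to every point of $\Gamma$, shows that $e$ is magical and that $\Gamma+h_e/2\subset\overline\Pi_e$. So $\bgo\subset\ago_e$, with equality by the maximality of $r$. As $\Gamma$ is relatively open, $\Gamma+h_e/2\subset\Pi_e$. By assertion 3 of lemma \ref{lem:magic}, $e$ is relevant. The other inclusion holds because $x+h_e/2\in\Pi_e$ implies $e\in\sgo_0$ and $S_e\subset e+\sgo_+$.

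For $e\in\mc_\Gamma$ we put
$$\phi_e(h)=\int_{S_e(\AAA)}\Psi(h^{-1}\xi)\,d\xi,\qquad g_e(h)=\int_{\sgo_+(\AAA)}\Psi(h^{-1}(e+Y))\,dY .$$
By lemma \ref{lem:magic}, $\phi_e$ is left invariant under $A_eH_e(\QQ)$ and
\begin{equation}\label{eq:ge}
g_e(h)=\int_{U(\AAA)}\phi_e(\nu h)\,d\nu .
\end{equation}

\para[Tubes.]
Let $\xc=U(\AAA)M(\QQ)\backslash H(\AAA)$. Composing the Harish-Chandra map of $P$ with a projection onto $\bgo$, we get a continuous map $\pi:\xc\to\bgo$ such that $\pi(\exp(b)h)=b+\pi(h)$. Let $\xc^1=\pi^{-1}(0)$. In the coordinates $\exp(b)h$, with $h\in\xc^1$, the invariant measure of $\xc$ has the form $\exp(-2\rho(b))\,db\,dh$.

Let $Z\subset\Gamma$ be a compact polytope of dimension $r$ and let $C\subset\xc^1$ be compact. The \emph{tube} attached to $(Z,C,T)$ is the inverse image in $P(\QQ)\backslash H(\AAA)$ of $\{T^xh:x\in Z,\ h\in C\}$. By (R2), for large $T$, the tube injects into $[H]$, and tubes attached to distinct cells have disjoint images.

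\begin{lemma}\label{lem:tube}
The integral of $T^{-n}L^{-r}F_T$ over the tube tends to
$\vol(Z)\int_C\sum_{e\in\mc_\Gamma}g_e(h)\,dh$.
\end{lemma}

\begin{proof}
This integral equals
$$\int_Z\int_C\int_{[U]}T^{-n-2\rho(x)}\sum_{\xi\text{ elliptic}}\Psi(h^{-1}T^{-1}T^{-x}\nu^{-1}\xi)\,d\nu\,dh\,dx .$$
We may take $\nu$ and $h$ in fixed compact sets, so that $\xi$ stays in a fixed lattice. The operator $T^{-1}T^{-x}$ expands $\sgo_{x<-1}$, fixes $\sgo_0$ and contracts $\sgo_+$, uniformly for $x\in Z$. Hence, for large $T$, only the $\xi\in e+\sgo_+(\QQ)$ contribute, with $e$ in a fixed finite subset of $\mc_\Gamma$.

Fix $e$. The set $\nu^{-1}(e+\sgo_+(\QQ))$ is a translate of a lattice of covolume $1$ in $\sgo_+(\AAA)$, and it varies in a compact family. By \eqref{eq:eps} and the equality $\eps(x)=0$, the determinant of $T^{-1}T^{-x}$ on $\sgo_+$ is $T^{-n-2\rho(x)}$. So the normalized sum over all of $e+\sgo_+(\QQ)$ is a Riemann sum which tends to $g_e(h)$, uniformly in $x$, $\nu$ and $h$.

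It remains to discard the non-elliptic $\xi$ in this sum. They contribute nothing if $\Psi$ is elliptic. In maximal rank, the archimedean components of the corresponding sample points lie on the fixed hypersurface $\disc=0$ of $e+\sgo_+(\RR)$. This is a closed null set, so their contribution tends to $0$.
\end{proof}

\begin{lemma}\label{lem:unfold}
We have
$$\sum_{\dim\Gamma=r}\vol(\Gamma)\int_{\xc^1}\sum_{e\in\mc_\Gamma}g_e(h)\,dh=I(\Psi).$$
\end{lemma}

\begin{proof}
Fix $\Gamma$ and a function $\chi\geq0$ on $\bgo$ with integral $1$. By \eqref{eq:ge}, $g_e(\exp(b)h)=\exp(2\rho(b))g_e(h)$. So the integral over $\xc^1$ equals
\begin{align*}
\int_\xc\chi(\pi(h))\sum_{e\in\mc_\Gamma}g_e(h)\,dh
&=\sum_{e\in\mc_\Gamma/M(\QQ)}\int_{A_eM_e(\QQ)\backslash H(\AAA)}\phi_e(h)\,dh\\
&=\sum_{e\in\mc_\Gamma/M(\QQ)}[H_e(\QQ):M_e(\QQ)]\,\frac{I_e(\Psi)}{\vol(\Pi_e)} .
\end{align*}
Here $M_e=M\cap H_e$. For $x\in\Gamma$, this group is the stabilizer of $x+h_e/2\in\Pi_e$ in $H_e$. So, by \eqref{eq:MG}, the last sum is
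$$\sum_e\#\{y\in\Pi_e:y-h_e/2\text{ is $H(\QQ)$-conjugate to }x\}\ \frac{I_e(\Psi)}{\vol(\Pi_e)},$$
where $e$ now runs over the $H(\QQ)$-orbits of relevant elements. The map $\Pi_e\to\Sigma$ that sends $y$ to the dominant conjugate of $y-h_e/2$ is piecewise isometric. Hence the integral of the above cardinality over the cells of dimension $r$ is $\vol(\Pi_e)$.
\end{proof}

\para[End of the proof.]
Take one tube for each cell of dimension $r$, and let the sets $Z$ and $C$ exhaust $\Gamma$ and $\xc^1$. The two lemmas give
$$\liminf T^{-n}L^{-r}N(\Psi,T)\geq I(\Psi).$$
In particular $I(\Psi)$ is finite, by assertion 1.

For the upper bound, fix $R,\eta>0$. In each cell of dimension $r$ choose compact polytopes $Z'\subset Z$, with $Z'$ in the relative interior of $Z$, so that the complement $\Sigma'$ of all the $Z'$ in $\Sigma$ has $r$-dimensional volume at most $\eta$. If the sets $C$ are large enough, then for large $T$ the image of $\exp(z)\Omega$ lies in a tube whenever $z$ is within distance $R$ of one of the $LZ'$. Any other $z$ satisfies $\dist(z,L\Sigma)>R$ or $\dist(z,L\Sigma')\leq R$. By (R1) and \eqref{eq:major}, the integral of $T^{-n}L^{-r}F_T$ outside the tubes is
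$$O(\exp(-\delta R/2))+O_R(\eta)+o(1).$$
We let $T\to\infty$, then $\eta\to0$, then $R\to\infty$. This gives $\limsup T^{-n}L^{-r}N(\Psi,T)\leq I(\Psi)$.\qed

\subsection{Nilpotent expansion and homogeneity}

\para
For $\Phi\in\Cc(\sgo(\AAA))$ and $t>0$, let $\Phi_t(X)=\Phi(t^{-1}X)$. We consider
$$J(\Phi)=\int_{[H]}\Big(\sum_{X\in\nc(\QQ)}\Phi(h^{-1}X)\Big)\,dh .$$
Fix a prime $u$. We call $\Phi_u\in\Cc(\sgo(\QQ_u))$ \emph{convergent} if the inner sum is integrable on $[H]$ for every $\Phi=\Phi_u\otimes\Phi^u$ with $\Phi^u\in\Cc(\sgo(\AAA^u))$. Very cuspidal functions provide examples, by lemma \ref{lem:descent}. Until the end of section 2, $\Phi_u$ is a fixed convergent function and $\Phi=\Phi_u\otimes\Phi^u$.

\begin{theorem}\label{thm:homog}
There are finitely many linear forms $J_{d,j}$, where $j\geq0$ is an integer and $d=d(X)$ for some nilpotent $X$, such that for all $t>0$
$$J(\Phi_t)=\sum_{d,j}t^d\,(-\log t)^j\,J_{d,j}(\Phi).$$
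Each $J_{d,j}$ is invariant under $H(\AAA^u)$, depends only on the restriction of $\Phi$ to $\nc(\AAA)$, and is a distribution in the archimedean component.
\end{theorem}

\begin{proof}
The form $J$ has the three stated properties. For the last one, note that it is a pointwise limit of integrals over compact subsets of $[H]$. In particular $g(t)=J(\Phi_t)$ is continuous.

Let $p\neq u$ be a prime. Choose $q=p^{2a}$, with $a\geq1$, such that $\Phi$ is invariant under multiplication by $q$ at the finite places other than $p$. Let $\sigma$ be the operator that replaces $\Phi_p(X)$ by $\Phi_p(q^{-1}X)$. Since $q\nc(\QQ)=\nc(\QQ)$, we have
\begin{equation}\label{eq:shift}
J(\sigma\Phi_t)=J(\Phi_{t/q}).
\end{equation}

The group $H(\QQ_p)$ has finitely many orbits $\oc$ in $\nc(\QQ_p)$. Let $X\in\oc$ and let $\lambda$ be the cocharacter with derivative $h_X$. The map $q\,\lambda(p^a)^{-1}$ preserves $\oc$ and fixes $X$. On the tangent space $\hgo/\hgo^X$ it acts by $\lambda(p^a)^{-1}$, with determinant $q^{d(X)}$. So, if $\oc$ carries an invariant measure $\mu$, then
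\begin{equation}\label{eq:scal}
\mu(\sigma\Phi_p)=q^{-d(X)}\mu(\Phi_p)\qquad(\Phi_p\in\Cc(\oc)).
\end{equation}
Otherwise $\Cc(\oc)$ has no coinvariants. Now $\Cc(\nc(\QQ_p))$ has a filtration with quotients $\Cc(\oc)$. Hence $\prod_\oc(\sigma-q^{-d(\oc)})$ kills its $H(\QQ_p)$-coinvariants. By \eqref{eq:shift}, the same polynomial in the operator $g(t)\mapsto g(t/q)$ kills $g$.

We repeat this with a second prime $p'\neq u$ and a power $q'$ of it. The translates of $g$ under $q^\ZZ q'^{\ZZ}$ then span a finite-dimensional space. This subgroup is dense in $\RR_+^\times$ and $g$ is continuous, so the space is stable under all dilations. Thus $g$ is a combination of functions $t^s(\log t)^j$, with $j$ less than the number of orbits at $p$. For each exponent $s$, the number $q^{-s}$ is one of the $q^{-d(\oc)}$ and $q'^{-s}$ is positive. As $\log q/\log q'$ is irrational, $s$ is real, and so $s=d(\oc)$ for some $\oc$. Finally each coefficient $J_{d,j}(\Phi)$ is a fixed linear combination of finitely many values $J(\Phi_t)$, so it inherits the properties of $J$.
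\end{proof}

\subsection{The leading term}

\para
We can now identify the dominant coefficient.

\begin{theorem}\label{thm:lead}
Assume that $\hat\Phi$ is elliptic, or that one of the conditions (a), (b), (c) of theorem \ref{thm:main} holds. Then $J_{0,j}(\Phi)=0$ for $j>r$, and $J_{0,r}(\Phi)=I(\hat\Phi)$.
\end{theorem}

Suppose first that $\hat\Phi$ is elliptic. If $X\in\sgo(\QQ)$ and $\Phi_t(h^{-1}X)\neq0$, the non-leading coefficients of the characteristic polynomial of $\ad X$ have bounded denominators and are $O(t)$. So $X$ is nilpotent when $t$ is small. The Poisson formula then gives $J(\Phi_{1/T})=T^{-n}N(\hat\Phi,T)$, and we apply theorem \ref{thm:count}.

In the other cases, $I(\hat\Phi)$ converges absolutely for all $\Phi$. In case (b) this is part of theorem \ref{thm:count}. In cases (a) and (c), we shall see that $I=I_0$, so that $I(\hat\Phi)$ is a constant multiple of $\Phi(0)$. Let $\dc$ be one of the forms $J_{0,j}$ with $j>r$, or the form $J_{0,r}(\Phi)-I(\hat\Phi)$. We know that $\dc(\Phi)=0$ when $\hat\Phi$ is elliptic. We show that $\dc=0$ by varying one local component of $\Phi$.

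\para[Case (a).]\label{S:a}
The only rational magical element is $0$, so $I=I_0$. View $\dc$ as an invariant distribution in $\Phi_w$, supported on $\nc(\QQ_w)$. By \eqref{eq:shift} with $p=w$, it is killed by a power of $\sigma-1$. If an orbit is open in the support of such a distribution, the restriction to it is a non-zero invariant measure, and \eqref{eq:scal} shows that the orbit is magical. Hence the support lies in the closure of the set of magical elements.

So $\dc$ is a multiple of $\Phi_w(0)$. We can take $\hat\Phi_w\geq0$ non-zero and supported in the elliptic set. Then $\Phi_w(0)\neq0$ and $\dc(\Phi)=0$, whence $\dc=0$. If $w$ is a place of a number field, we apply the support argument at the prime below $w$. The $w$-component vanishes on the support, and we conclude in the same way.

\para[Case (b).]
We first check that $I(\hat\Phi)$ depends only on the restriction of $\Phi$ to $\nc(\AAA)$. Let $e$ be magical and $x=-h_e/2$, and let $U$ be as in lemma \ref{lem:magic}. In $I_e(\hat\Phi)$ we may integrate first over $U(\AAA)\times S_e(\AAA)$. By that lemma and Fourier inversion, this inner integral is
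$$\int_{\sgo_{x>-1}(\AAA)}\hat\Phi(h^{-1}(e+Y))\,dY=\int_{\sgo_{x\geq1}(\AAA)}\Phi(h^{-1}X)\,\psi(\langle e,X\rangle)\,dX,$$
and $\sgo_{x\geq1}\subset\nc$.

Now view $\dc$ as an invariant distribution in $\Phi_\infty$. It is tempered. For $I$ this follows from theorem \ref{thm:count}. For $J_{0,j}$ it follows by a dyadic partition of unity from the fact that $J_{0,j}(\Phi_t)$ is a polynomial in $\log t$ whose coefficients are distributions. The invariant polynomials without constant term vanish on $\nc$, so they kill $\dc$. Thus $\hat\dc$ is an invariant eigendistribution of the invariant differential operators with constant coefficients. If $\hat\Phi_\infty=\disc\cdot\hat\Phi'$ with $\Phi'\in\Cc(\sgo(\RR))$, then $\hat\Phi$ is elliptic by \S\ref{S:ell}. Hence $\disc\cdot\hat\dc=0$.

We use the following theorem of Sekiguchi \cite{Se}, see also \cite{LS}. Suppose that the restricted root multiplicities of the complexified pair satisfy $m_\alpha+m_{2\alpha}\leq2$. Then an invariant eigendistribution on $\sgo(\RR)$ which vanishes on the regular semisimple set is zero. In maximal rank the restricted root system is reduced and all multiplicities are $1$. So $\dc=0$.

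\para[Case (c).]\label{S:c}
Here $\sgo$ consists of the odd endomorphisms $(a,b)$ of a $\ZZ/2$-graded space of dimension $(k,k)$. Let $e\neq0$ be magical, over any field of characteristic $0$. The square $e^2$ lies in $\hgo^e$ and has weight $4$, so it is zero. By \eqref{eq:crit}, all Jordan blocks of $e$ have size $2$ and the weight $2$ space of $\ggo$ lies in $\sgo$. Hence $e=(a,0)$ with $a$ invertible, or $e=(0,b)$ with $b$ invertible. These form two orbits, with centralizer $PGL_k$. Since $\dim\ago_0=1$, we have $r=1$ and $I=I_0$.

Fix a prime $w\neq u$. Let $\ell_1$ and $\ell_2$ be the distributions obtained by integrating $\hat\Phi_w$ against $\log|\det a|$ and $\log|\det b|$. Each is supported on the closure of one of the two orbits, and neither is supported at $0$. Modulo $\Phi_w(0)$, they are invariant under $H(\QQ_w)$ and under dilations. We apply the support argument of \S\ref{S:a} on $\nc(\QQ_w)\setminus\{0\}$. It shows first that $\ell_1$ and $\ell_2$ restrict to non-zero invariant measures on the two orbits. It then shows that $\dc$ is a combination of $\ell_1$, $\ell_2$ and $\Phi_w(0)$.

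So $\dc$ integrates $\hat\Phi_w$ against a combination of $1$, $\log|\det a|$ and $\log|\det b|$. This combination vanishes on the elliptic set. That set contains every $(a,b)$ such that $ab$ is invertible with irreducible characteristic polynomial, and this condition is preserved when $a$ and $b$ are rescaled separately. Therefore $\dc=0$. This completes the proof of theorem \ref{thm:lead}.\qed

\section{The unipotent contribution}\label{sec:unip}

\subsection{Algebraic situation}

\para
If $g\theta(g)^{-1}$ is unipotent, it equals $\exp(2X)$ for a unique $X\in\nc$, and $\exp(-X)g\in G^\theta$. So $(X,h)\mapsto\exp(X)h$ is an isomorphism from $\nc\times G^\theta$ onto the closed subvariety of these $g$. Let $\yc$ be the image of $\nc\times H$.

There is a bi-$H$-invariant morphism $c$ from $G$ to an affine space, defined over $\QQ$, with $c^{-1}(0)=\yc$. Indeed, the characteristic polynomial of $g\theta(g)^{-1}$ in a faithful representation cuts out $\exp(\nc)G^\theta$. In this set, $\yc$ and its complement are closed and stable under the reductive group $H\times H$, so an invariant function separates them.

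For $\phi\in\Cc(G(\AAA))$ we put
$$K_\phi(g,g')=\sum_{\gamma\in G(\QQ)}\phi(g^{-1}\gamma g'),\qquad\phi_H(X)=\int_{H(\AAA)}\phi(\exp(X)h)\,dh\quad(X\in\nc(\AAA)),$$
and we use the same notation $\phi_H$ locally. The function $\phi_H$ has compact support and extends to an element of $\Cc(\sgo(\AAA))$. The integral $J(\phi_H)$ is the unipotent contribution of the relative trace formula.

\begin{lemma}\label{lem:descent}
Let $\phi=\phi_\infty\otimes\phi_\fin$ be very cuspidal at $u$.
\begin{enumerate}
\item If $c$ is small enough on the support of $\phi_\infty$, in terms of the support of $\phi_\fin$, then
$$\int_{[H]\times[H]}K_\phi(h,h')\,dh\,dh'=J(\phi_H).$$
\item Every extension $\Phi_u$ of $(\phi_u)_H$ is convergent.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $K_\phi$ has uniform moderate growth and is cuspidal in each variable. So it decreases rapidly, and it is integrable on $[H]\times[H]$, see \cite{AGR} and \cite[\S3]{GH}. If $\phi(h^{-1}\gamma h')\neq0$, then $c(\gamma)$ lies in a fixed lattice and is small. Hence $\gamma\in\yc(\QQ)=\exp(\nc(\QQ))H(\QQ)$, and
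$$\int_{[H]}K_\phi(h,h')\,dh'=\sum_{X\in\nc(\QQ)}\phi_H(h^{-1}X).$$
This proves 1, together with the integrability of the last sum.

Let $\Phi^u\in\Cc(\sgo(\AAA^u))$, and let $\chi\in\Cc(H(\AAA^u))$ have integral $1$. We may assume that both are pure tensors. The coordinates $X$ and $h$ on the closed subvariety $\yc$ are restrictions of polynomial maps. So the function $\exp(X)h\mapsto\Phi^u(X)\chi(h)$ extends to some $\phi^u\in\Cc(G(\AAA^u))$. We multiply its archimedean component by $\zeta\circ c$, where $\zeta$ is smooth, has small support and satisfies $\zeta(0)=1$. The first part now applies to $\phi_u\otimes\phi^u$ and gives 2.
\end{proof}

Thus theorems \ref{thm:homog} and \ref{thm:lead} apply to the unipotent contribution of every very cuspidal function.

\para[Elliptic test functions.]
The following construction of cuspidal functions goes back to Harish-Chandra, cf.\ \cite{BP}. Let $\xi_1\in\sgo(\QQ_u)$ have no $G(\QQ_u)$-conjugate in a proper parabolic $\QQ$-subalgebra. This property is open in $\ggo(\QQ_u)$. So there is a lattice $\Lambda_1\subset\ggo(\QQ_u)$, the sum of a lattice of $\hgo$ and a lattice of $\sgo$, such that all elements of $\xi_1+\Lambda_1^\perp$ have the property. Here $\perp$ refers to $\psi(\langle\cdot,\cdot\rangle)$.

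For a large even integer $a$, put $\Lambda=u^a\Lambda_1$ and $\xi_0=u^{-a}\xi_1$. By the Campbell-Hausdorff formula,
$$K_u=\exp(\Lambda)=\exp(\Lambda\cap\sgo)\exp(\Lambda\cap\hgo)$$
is a group and $\psi_0(\exp Y)=\psi(\langle\xi_0,Y\rangle)$ is a character of it. Let $f_u=\vol(K_u)^{-1}\overline{\psi_0}\,\mathbf 1_{K_u}$.

\begin{lemma}\label{lem:type}
The idempotent $f_u=f_u*f_u^*$ is very cuspidal. The function $(f_u)_H$ has an extension $\Phi_u$ such that $\hat\Phi_u$ is a positive multiple of the characteristic function of $\xi_0+(\Lambda^\perp\cap\sgo)$. This set consists of elliptic elements.
\end{lemma}

\begin{proof}
The integral of $f_u(g\nu g')$ over $N(\QQ_u)$ vanishes unless $\psi_0$ is trivial on $K_u\cap N'$, where $N'=g'^{-1}Ng'$. In that case $\xi_0\in(\ngo'\cap\Lambda)^\perp=\mathfrak p'+\Lambda^\perp$, where $\mathfrak p'$ is the parabolic subalgebra with nilradical $\ngo'$. This is excluded.

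If $X$ is nilpotent and $\exp(X)h\in K_u$, then $\exp(2X)=\exp(2X')$ for some $X'\in\Lambda\cap\sgo$. So $X=X'$ and $h\in K_u\cap H$, on which $\psi_0$ is trivial. We may therefore take for $\Phi_u$ a positive multiple of $\psi(-\langle\xi_0,X\rangle)\mathbf 1_{\Lambda\cap\sgo}(X)$.
\end{proof}

\subsection{Proof of the main results}

\para[The archimedean test function.]
Let $m$ be an even function on $\RR$ whose Fourier transform lies in $\Cc(\RR)$.

\begin{lemma}\label{lem:wave}
For small $t>0$ we have $m(t\sqrt\Delta)=R(k_t)$, where $k_t\in\Cc(G(\RR))$ is supported within distance $O(t)$ of $1$. There are functions $\Phi^{(t)}$ and $\Phi_m$ in $\Cc(\sgo(\RR))$ such that
$$(k_t)_H(X)=t^{-n}\Phi^{(t)}(t^{-1}X)\quad(X\in\nc(\RR)),\qquad\hat\Phi_m(\xi)=m(2\pi|\xi|),$$
and $\Phi^{(t)}=\Phi_m+O(t)$ in $\Cc(\sgo(\RR))$.
\end{lemma}

\begin{proof}
The operator $m(t\sqrt\Delta)$ is an average of the operators $\cos(st\sqrt\Delta)$ over bounded $s$. The first assertion follows from finite propagation speed \cite{CGT}.

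In the coordinate $Y\mapsto\exp(tY)$, the operator $t^2\Delta$ becomes an elliptic operator $\Delta_t$. It depends smoothly on $t\geq0$, and $\Delta_0$ is the Euclidean Laplacian. The function $\kappa_t(Y)=t^{\dim G}k_t(\exp tY)$ is $m(\sqrt{\Delta_t})\delta_0$, and its support is bounded. Energy estimates show that $\cos(s\sqrt{\Delta_t})\delta_0$ is Lipschitz in $t$, uniformly for bounded $s$, in a Sobolev space of fixed negative order. Replacing $m(s)$ by $s^{2i}m(s)$, we see that $\Delta_t^i\kappa_t$ is Lipschitz in the same space for every $i$. By elliptic estimates, $\kappa_t=\kappa_0+O(t)$ in $\Cc(\ggo(\RR))$.

If $X$ is nilpotent and $\exp(tX)h$ is in the support of $k_t$, then $X$ is bounded and $h=\exp(tY)$ with $Y\in\hgo(\RR)$ bounded. This is because the coordinates on $\yc$ are polynomial. The change of variable $h=\exp(tY)$ gives the result, with $\Phi_m(X)=\int_{\hgo(\RR)}\kappa_0(X+Y)\,dY$.
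\end{proof}

\para[Proof of theorem \ref{thm:main}.]
Let $t=1/T$ and $\phi=k_t\otimes(f*f^*)$. The operators $R(f)$ and $R(f^*)$ have cuspidal image. Hence
$$K_\phi(g,g')=\sum_im(\sqrt{\lambda_i}/T)\,R(f)\varphi_i(g)\,\overline{R(f)\varphi_i(g')} .$$
The eigenvalue counting function and the rapid decay seminorms of $\varphi_i$ grow at most polynomially in the eigenvalue. So we may integrate term by term over $[H]\times[H]$. For large $T$, lemmas \ref{lem:descent} and \ref{lem:wave} show that the result is $T^nJ\big((\Phi^{(t)}\otimes\Phi_\fin)_t\big)$. By theorem \ref{thm:homog}, for every $\eta>0$,
\begin{equation}\label{eq:smooth}
\sum_im(\sqrt{\lambda_i}/T)\,|\pc_H(R(f)\varphi_i)|^2=T^n\sum_jJ_{0,j}(\Phi_m\otimes\Phi_\fin)\,L^j+O(T^{n-1/2+\eta}).
\end{equation}

Let $j\geq0$ be such that $J_{0,j'}(\Phi_m\otimes\Phi_\fin)=0$ for all $j'>j$ and all $m$. Consider the positive measures on $[0,\infty)$
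$$\mu_T=T^{-n}L^{-j}\sum_i|\pc_H(R(f)\varphi_i)|^2\,\delta_{\sqrt{\lambda_i}/T}.$$
By \eqref{eq:smooth}, $\mu_T(m)$ tends to $J_{0,j}(\Phi_m\otimes\Phi_\fin)$. A single $m\geq0$ which is positive on $[0,1]$ gives $W(T,f)\ll T^nL^j$. Hence $\mu_T([0,s])\ll(1+s)^{n+1}$, uniformly for large $T$. The functions $m$ are dense among even Schwartz functions. So $\mu_T$ converges vaguely to a tempered measure $\mu$, with $\mu(m)=J_{0,j}(\Phi_m\otimes\Phi_\fin)$.

Comparing $\mu_{sT}$ with $\mu_T$, we see that $\mu([0,s])=s^n\mu([0,1])$. In particular $\mu$ has no atom, and
$$T^{-n}L^{-j}W(T,f)=\mu_T([0,1])\longrightarrow\mu([0,1]).$$
If $j$ is chosen minimal and is positive, then $\mu\neq0$. This proves assertion 1.

Under the hypotheses of assertions 2 and 3, theorem \ref{thm:lead} allows us to take $j=r$. It gives $\mu(m)=I(m(2\pi|\cdot|)\otimes\hat\Phi_\fin)$ for all $m$. Both sides are tempered measures in $m$, so they agree on the characteristic function of $[0,1]$. This is \eqref{eq:main}.\qed

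\para[Proof of corollary \ref{cor:ex}.]
We have
$$I_0(\mathbf 1_B\otimes\hat\Phi_\fin)=\vol(\Pi_0)\,\vol(A_0H(\QQ)\backslash H(\AAA))\,\vol(B)\,\|f\|_H^2 ,$$
which is the right-hand side of \eqref{eq:naive} when $\ago_0=0$. Assertion 2 thus follows from case (c) and \S\ref{S:c}.

For assertion 1, let $E/F$ be a quadratic extension of number fields and let $D=E\oplus E\iota$ be a quaternion algebra, with $\iota^2\in F^\times$. Then $G=PGL_k(D)$ and $\sgo=M_k(E)\iota$. Let $w\nmid u$ be a finite place of $F$ which is inert in $E$. A maximal $F_w$-split torus of $H$ has the same non-zero weights on $\hgo$ and on $\sgo$. But for a magical $e\neq0$, the highest eigenvalue of $h_e$ occurs only in $\sgo$, by \eqref{eq:crit}. So there is no such $e$ over $F_w$. Next choose $a\in GL_k(F_w)$ such that $a^2$ has irreducible characteristic polynomial. The semilinear map $\xi=a\iota$ stabilizes no proper non-zero $E_w$-subspace, because the characteristic polynomial of $\xi^2$ on such a subspace would have coefficients in $F_w$. So $\xi$ is elliptic, and case (a) applies with $\ago_0=0$.

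For assertion 3, the pair has maximal rank, $H$ is semisimple and $\sgo$ consists of the self-adjoint endomorphisms of trace zero. Let $e\neq0$ be nilpotent. If it has more than one Jordan block, its kernel contains independent $h_e$-eigenvectors $v$ and $v'$, of positive and non-negative weight respectively. Then $v\wedge v'\in\hgo^e$ has positive weight, and $e$ is not magical. If $e$ has a single block, it commutes only with polynomials in $e$. These are self-adjoint, so $H_e$ is finite. Such an $e$ exists over $\QQ$ exactly when $Q$ has Witt index $\lfloor k/2\rfloor$. Hence $r=0$, and case (b) gives the stated formulas.

Finally let $Q$ be split and let $e$ be regular. Then $S_e$ is a Kostant section of $\mathfrak{sl}_k$. So $S_e(\QQ_u)$ contains an element $\xi_1$ with irreducible characteristic polynomial, and we take $f_u$ as in lemma \ref{lem:type}. Since $a$ is even, $\xi_0$ is $H(\QQ_u)$-conjugate to an element of $S_e$. Let $f^u$ be the characteristic function of $\prod_{p\neq u}K_p$, where $K_p=SL_k(\ZZ_p)$ for large $p$ and $K_p$ is a group $\exp(\Lambda)$ as above for the other $p$. The computation of lemma \ref{lem:type} shows that $\Phi^u_\fin$ can be chosen to be a positive multiple of the characteristic function of a lattice. Then $\Psi=\mathbf 1_B\otimes\hat\Phi_\fin$ is non-negative, so every term of $I(\Psi)$ is non-negative. The interior of its support meets $H(\AAA)S_e(\AAA)$: take $\xi_0$ at $u$, take $e$ at almost all places, and take conjugates of $e$ close to $0$ at the remaining ones. Therefore $I_e(\Psi)>0$.\qed

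\end{document}
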